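# DT4 invariants of the sextic fourfold from curve counts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce the DT4 theory of the sextic Calabi–Yau fourfold, in every rank and including the counting of surfaces, to curve counting and finitely many further numbers. Each semistable invariant is a universal Lie polynomial in monodromy translates of the structure sheaf, of the invariants of sheaves of dimension at most one, and of finitely many invariants of virtual dimension zero. The reason is that the Hodge–Riemann relations forbid attractor classes of positive virtual dimension. To apply this, we lift the mirror periods to Bridgeland stability conditions on the Fermat sextic and prove CY4 wall-crossing for them without framing functors.

## 1 Introduction

Moduli spaces of stable sheaves on a Calabi–Yau fourfold (CY4) carry virtual classes [BJ, OT]. Their dependence on stability is governed by a formula conjectured by Gross–Joyce–Tanaka [GJT] and proved by Bojko–Kuhn–Liu–Thimm [BKLT]. To compute with such a formula one also needs *initial data*: a small set of invariants from which all others are reached by crossing walls.

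On compact CY4s, the well-studied invariants count points [Bo] and curves [KP, CMT, CT, KT]. Surface counts were introduced in [BKP1], and different versions of them are compared in [BKP2]. We know of no earlier result determining them, or the invariants of higher rank, from simpler data. On threefolds, Feyzbakhsh–Thomas [FT] reduce every rank to rank one, and thus to curves. On a fourfold, rank one already contains all surfaces.

This paper finds initial data for the sextic fourfold. Apart from finitely many numbers, they are counts of points and curves.

### 1.1 Invariants of the Sextic

**1.1.1.** Let $X\subset\mathbb P^5$ be the Fermat sextic, with hyperplane class $H$. Call a numerical class *flat* if its Chern character lies in $\mathbb Q[H]$. These are the classes that stay algebraic on all smooth sextics, and the only ones that can have non-zero unreduced invariants [BKP1]. They form an even lattice $\Lambda$ of signature $(3,2)$ for the Euler form $\chi$. Put
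$$T(E)=\operatorname{Cone}(R\Gamma(E)\otimes\mathcal O\to E),\qquad L(E)=E\otimes\mathcal O(1),\qquad \Phi=T\circ L,$$
and let $\Gamma$ be the group generated by $T$, $L$ and $[1]$. Let $\operatorname{Stab}^\dagger(X)$ be the component of the space of stability conditions, with respect to $\Lambda$, containing Li's large volume stability conditions [Li2].

**1.1.2.** Since $H^3(X,\mathbb Z)=0$, the stack $\mathcal M$ of perfect complexes is orientable [JU]. Fix an orientation. Joyce's Lie algebra $\mathfrak g$ has component $H_*(\mathcal M^{\rm pl}_\alpha,\mathbb Q)$ in class $\alpha\ne0$, where pl denotes rigidification; see [BKLT, §3.3]. The group $\Gamma$ acts on $\mathfrak g$ by pushforward, corrected by its effect on the orientation. The semistable invariants are classes $z_\alpha(\sigma)\in H_{2-\chi(\alpha,\alpha)}(\mathcal M_\alpha^{\rm pl},\mathbb Q)$. In particular,
$$z_\alpha(\sigma)=0\quad\text{if }\chi(\alpha,\alpha)>2. \tag{1.1}$$
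Write $e_{\mathcal O}$ for the point class of $\mathcal O$. Write $z_{d,n}$ for the Gieseker invariant of sheaves of dimension at most one, degree $d\ge0$ and Euler characteristic $n$.

### 1.2 Results

**1.2.1. Theorem.** *There are finitely many invariants $r_1,\dots,r_k$ of virtual dimension zero with the following property. Let $\alpha\in\Lambda$. Let $\sigma$ be any point of $\operatorname{Stab}^\dagger(X)$, or Gieseker stability if $\operatorname{rk}\alpha>0$. Then $z_\alpha(\sigma)$ is a universal Lie polynomial, with rational coefficients, in $\Gamma$-translates of $e_{\mathcal O}$, of the $z_{d,n}$, and of $r_1,\dots,r_k$.*

Here *universal* means that the identity follows formally from the wall-crossing formula (1.2) along paths of central charges, from (1.1), and from the support inequalities of §7.1.1. No further geometry of moduli spaces enters.

The classes of the $r_i$ are singled out by a condition on periods in §7.2.1. We have not listed them or evaluated the $r_i$, and we do not know whether they can be omitted. Nor do we address the comparison of the $z_{d,n}$ with Gopakumar–Vafa invariants [CMT, CT].

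**1.2.2.** Brackets and the action of $\Gamma$ are computed by tautological classes, and virtual classes are deformation invariant. This gives the following consequence.

**Corollary.** *On any smooth sextic fourfold, consider a moduli space of stable sheaves of flat class and positive rank coprime to $c_1/H$, for instance a Hilbert scheme of surfaces. Every tautological integral over its virtual class is a universal polynomial in the degrees of the components of the $r_i$ and in tautological integrals over the components of the $z_{d,n}$.*

**1.2.3.** The proof needs two further results. The first realizes the stringy Kähler moduli space of $X$. Let $B$ be the universal cover of $\{\psi\in\mathbb C:\psi^6\ne1\}$.

**Theorem.** *The mirror periods $Z_\psi$ of §3.2 lift to a holomorphic map $B\to\operatorname{Stab}^\dagger(X)$. Modulo the action of $\mathbb C$, its monodromies at the Gepner, conifold and large volume points are $\Phi$, $T^{-1}$ and $L$. In each class of positive rank, or of dimension at most one, Gieseker stability agrees with some point of $\operatorname{Stab}^\dagger(X)$.*

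Gepner stability conditions on hypersurfaces were constructed by Aravena–Liu–Tevelev, who conjecture that they are connected to large volume [ALT, Conjecture 1.11]. Large volume limits of Li's stability conditions are studied in [Xu].

**1.2.4.** The theorem of [BKLT] assumes a framing functor, and we do not know one for these stability conditions. The second result removes that assumption in our setting.

**Theorem.** *For $\sigma\in\operatorname{Stab}^\dagger(X)$ and $\alpha\in\Lambda$ there are $\Gamma$-equivariant classes $z_\alpha(\sigma)$ as in §1.1.2. They are the virtual classes when there are no strictly semistable objects, and the classes of [BKLT] for Gieseker stability. Given $\sigma$, a phase $\phi$ and a mass bound, every $\sigma'$ near $\sigma$ satisfies*
$$\exp\Big(\sum_{\beta}z_\beta(\sigma)\Big)=\prod_{\phi'\text{ decreasing}}\exp\Big(\sum_{\phi_{\sigma'}(\beta)=\phi'}z_\beta(\sigma')\Big) \tag{1.2}$$
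*in $U(\mathfrak g)$, in all classes below that mass. Here $\beta$ runs over flat classes of $\sigma$-phase $\phi$.*

### 1.3 General Methods

**1.3.1.** We use the split attractor flow of Denef [De] and Kontsevich–Soibelman [KS]; see [BDLP] for local $\mathbb P^2$. One moves in $B$ so as to decrease the normalized mass of $\alpha$. Walls contribute classes of smaller mass, so the initial data sit at the boundary and at local minima.

On a threefold, the local minima are expected to carry infinitely many unknown invariants. Our main observation is that on a fourfold a local minimum forces $\chi(\alpha,\alpha)>0$. By (1.1), almost nothing survives there.

**1.3.2.** To construct the family, we perturb the mirror potential until stability conditions can be glued from exceptional objects, in the spirit of [CP, HL]. We then return to the unperturbed potential by a Hartogs argument. The boundary points are analysed with Koszul complexes and with an order on stability conditions taken from [Li1].

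For Theorem 1.2.4, we replace framing functors by vector bundles that need not be additive, obtained by Gabber's method [Ga, Ho]. The flags follow [Mo, Jo], and their virtual classes come from [BKLT, §2]. Defining invariants as logarithms follows the pattern of [Jo, KM].

### 1.4 Notation and Conventions

We work over $\mathbb C$. Central charges on $X$, and the seminorm $\|\cdot\|$, factor through the orthogonal projection to $\Lambda_{\mathbb R}$. Each class comes tacitly with a choice of phase. The letter $C$ denotes varying positive constants.

For $\sigma=(Z,\mathcal P)$, the *factors* of an object are the stable factors of its Harder–Narasimhan (HN) factors. Its mass is $m_\sigma$ and its extreme phases are $\phi^\pm_\sigma$. We also use the following notation:

- $\sigma+a$ adds $a$ to all phases;
- $F^*\sigma$ has charge $Z\circ F$ and phases $\phi^\pm_\sigma(FE)$;
- $\sigma\le\tau$ means $\phi_\sigma^\pm(E)\le\phi^\pm_\tau(E)$ for all $E$;
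- $d(\sigma,\tau)$ is the supremum of $|\phi^\pm_\sigma-\phi^\pm_\tau|$.

## 2 Deformations of Stability Conditions

### 2.1 Standard Facts

**2.1.1.** All stability conditions have the support property, meaning that $C(\sigma)=\sup\|E\|/|Z(E)|$, over semistable $E$, is finite. We use the following facts from [Br], [BMS, Appendix A] and [Ik, Proposition 3.3].

(D1) The map $\sigma\mapsto Z$ is invertible on a ball whose radius depends only on $C(\sigma)$. Stability of an object is an open condition. Existence of a semistable object of given class is a closed condition. Mass functions in one component are comparable.

(D2) Let $Z_s$ be a path starting at the charge of $\sigma$. Suppose a quadratic form $Q$ is non-negative on $\sigma$-semistable objects and negative definite on every $\ker Z_s$. Then the path lifts, and $Q$ stays non-negative on semistable objects.

(D3) Along a smooth path, the mass and extreme phases of an object change at the rates given by its factors. If $\operatorname{Im}(e^{-i\pi\phi}Z)$ is constant, then so are $\mathcal P(\phi)$ and $\mathcal P(>\phi)$.

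(D4) The mass, and the weighted masses $\sum|Z(E_i)|e^{\pm\phi(E_i)}$ over factors $E_i$, are subadditive in triangles.

**2.1.2. Lemma** (cf. [Br, Lemma 6.4]). *Suppose $\sigma,\tau$ have the same charge and $\mathcal P_\tau(>\phi+1)\subset\mathcal P_\sigma(>\phi)\subset\mathcal P_\tau(>\phi-1)$ for some $\phi$. Then $\sigma=\tau$. This applies when $d(\sigma,\tau)\le1$.*

*Proof.* For $A\in\mathcal P_\tau(>\phi)$, the $\sigma$-truncation of $A$ to phases $\le\phi$ lies in both $\mathcal P_\sigma(\phi-1,\phi]$ and $\mathcal P_\tau(\phi,\phi+1]$. The corresponding half-planes are disjoint, so it vanishes. The hypothesis is symmetric. ∎

### 2.2 Holomorphic Families

**2.2.1. Lemma.** *Let $Z_{s,\lambda}$ be continuous for $s\in[0,1]$ and $|\lambda|\le1$, and holomorphic in $\lambda$. A continuous lift to stability conditions over $\{s=0\}\cup\{|\lambda|=1\}$ extends to all $(s,\lambda)$.*

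*Proof.* By (D1), it suffices to show that $C(\sigma_\lambda)$ is bounded by its supremum over the boundary, on any lifted disc. Maximize
$$\log\frac{\|E\|}{|Z_\lambda(E)|}-\epsilon\log|Z_\lambda(E)|+\epsilon|\lambda|^2$$
over pairs $(\lambda,E)$ with $E$ semistable at $\lambda$. The middle term leaves finitely many classes to consider, so the maximum exists. A maximizing $E$ is stable, since otherwise some factor has smaller mass and at least as large a ratio $\|\cdot\|/|Z|$. Thus $E$ stays stable nearby. The function is strictly subharmonic in $\lambda$, so $|\lambda|=1$. Let $\epsilon\to0$. ∎

**2.2.2. Lemma.** *Let $\sigma_\lambda$ be a holomorphic family on the unit disc. Suppose the derivatives in $\lambda$ satisfy $|Z^{(5)}|\le A\sum_{j\le4}|Z^{(j)}|$ on every class. Then $\sigma_0$-semistable objects satisfy $|Z_0^{(j)}(E)|\le C|Z_0(E)|$ for $j\le4$, with $C$ depending only on $A$.*

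*Proof.* Put $\rho=\frac14-|\lambda|^2$ and $v_j=Z^{(j)}(E)/Z(E)$. For $|\lambda|\le\frac12$, let $N(\lambda,E)$ be the infimum of the $N>0$ with $\sum_{j=1}^4(\rho/N)^{2j}|v_j|^2\le1$. Maximize $N|Z_\lambda(E)|^{-\epsilon}$ over semistable pairs. The vector $(v_j)$ is a convex combination of the vectors of the factors, so a maximizing $E$ is again stable.

At the maximum $\lambda_0$, put $\kappa=\rho/N$, $w_j=\kappa^jv_j$ and $x=(\lambda-\lambda_0)/\kappa$. Then $dw_j/dx=w_{j+1}-w_1w_j$. If $N\ge1$, then at $x=0$ we have $\sum_{j=1}^4|w_j|^2=1$ and $w_5=O(1/N)$.

Maximality says that $\sum_{j=1}^4g^{2j}|w_j|^2$ has a local maximum at $0$, where $g$ is $\rho|Z(E)|^{-\epsilon}$ divided by its value at $0$. The first two derivatives of $g$ are $O(1/N+\epsilon)$. Taking the Laplacian gives
$$\sum_{j=1}^4|w_{j+1}-w_1w_j|^2=O(1/N+\epsilon).$$
For large $N$ and small $\epsilon$, each $w_j$ is then close to $w_1^j$, while $w_1^5$ is close to $0$. This is impossible, so $N$ is bounded in terms of $A$. Let $\epsilon\to0$. ∎

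### 2.3 Pencils

**2.3.1. Lemma.** *Let $F$ be an autoequivalence acting on the lattice, with $\sigma\le F^*\sigma\le\sigma+1$.*

(a) *The charges $Z\circ(F-\lambda)$, for $\operatorname{Im}\lambda<0$, lift to a family $\sigma_\lambda$ which tends to $\sigma$ modulo $\mathbb C$ as $\lambda\to\infty$. Its semistable objects satisfy $\operatorname{Im}(Z(FE)\overline{Z(E)})\ge0$.*

(b) *Suppose $F^*\sigma\le\sigma+1-2\theta$ with $\theta>0$, and $\lambda=re^{-i\pi\theta}$ with $r>0$. Then, for a suitable even shift, $F^*\sigma\le\sigma_\lambda\le\sigma+1-\theta$. Consequently $F^*\sigma_\lambda\le\sigma_\lambda+1-\theta$.*

*Proof.* For (a), apply (D2) to $\operatorname{Im}((Z\circ F)\bar Z)+\epsilon|Z|^2-\epsilon^2\|\cdot\|^2$ and let $\epsilon\to0$.

For (b), the form $\operatorname{Im}(e^{i\pi\theta}(Z\circ F)\bar Z)-\epsilon\|\cdot\|^2$ is non-negative on $\sigma$-semistable objects for small $\epsilon$. By (D2), the family lifts over the closed half-plane $\operatorname{Im}r\le0$. By (D3) and positivity of the form, phases increase with real $r$. They run from $\sigma-\theta$ at $r=-\infty$ to $\sigma+1-\theta$ at $r=+\infty$. Both $F^*\sigma$ and the member at $r=0$ lie between these two, so they coincide by Lemma 2.1.2. ∎

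## 3 Background

### 3.1 Matrix Factorizations

**3.1.1.** Orlov's equivalence [Or] identifies $D^b(X)$ with graded matrix factorizations of $\sum x_i^6$. Under it, $\Phi$ is the grading shift, so $\Phi^6=[2]$. The objects $S_k=\Phi^k\mathcal O[-1]$ are shifts of the twisted residue fields, and they split-generate the category.

Let $p_k$ be the class of $\Phi^k\mathcal O_x$. Then $[S_k]=p_{k+1}-p_k$, and $p_0,\dots,p_5$ span $\Lambda_{\mathbb Q}$ with the single relation $\sum p_k=0$. The numbers $\chi(p_0,p_k)$ are $0,-1,4,-6,4,-1$. Writing $\zeta^x=e^{i\pi x/3}$, this circulant has eigenvalues $1,-9,16,-9,1$ at $\zeta,\dots,\zeta^5$.

**3.1.2. Lemma.** *Let $\sigma$ be a stability condition on $X$.*

(a) *If $L^*\sigma\le\sigma+1$, then $\sigma\le L^*\sigma$.*

(b) *If $\Phi^*\sigma\le\sigma+1-\epsilon$, then all $S_k$ are stable. Suppose also that $E,E'$ are semistable, $\phi(E')<\phi(E)$ and $\operatorname{Hom}(\Phi E,E')\ne0$. Then some $S'=S_k[i]$ has $\operatorname{Hom}(E,S')\ne0\ne\operatorname{Hom}(\Phi S',E')$, so that*
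$$\phi(\Phi S')\le\phi(E')<\phi(E)\le\phi(S').$$

(c) *If $\Phi^*\sigma=\sigma+\frac13$, then $\dim\operatorname{Hom}^*(S_k,E)\le Cm_\sigma(E)$ for all $E$.*

*Proof.* For $F=L$ or $\Phi$, the Koszul complex of the six coordinates gives a triangle $N(E)\to E\to K(E)$. Here $N(E)$ is an iterated extension of the objects $F^{-j}E[j-1]^{\oplus\binom6j}$ for $1\le j\le6$. For $F=L$ we have $K(E)=0$. For $F=\Phi$, the object $K(E)$ is the reduction of a minimal factorization modulo the maximal ideal:
$$K(E)=\bigoplus_{k=0}^5\operatorname{Hom}^*(E,S_k)^*\otimes S_k .$$
Taking masses and using Serre duality proves (c).

In (a) and (b) we have $N(FE)\in\mathcal P(\ge\phi(E))$. So a map from $FE$ to an object of smaller phase than $E$ factors through $K(FE)$. This proves (a) and the second claim of (b).

Finally, let $E$ be a stable subobject of the first HN factor of $S_k$. Then $S_k$ is a summand of $K(E)$, and $N(E)[1]\in\mathcal P(>\phi(E))$. Hence $S_k$ lies in $\mathcal P(\phi(E))$ and is a quotient of $E$ there. So $S_k=E$. ∎

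### 3.2 Periods

**3.2.1.** Put $h_m=6^m\Gamma(m/6)^6/\Gamma(m)$, with $\Gamma(\cdot)$ the gamma function, and define
$$A_j(\psi)=\sin^5\frac{\pi j}6\sum_{m\ge1,\ m\equiv j\ (6)}h_m\psi^m,\qquad Z_\psi(p_k)=\psi^{-1}\sum_{j=1}^5(-1)^{j-1}A_j(\psi)\,\zeta^{j(k-1/2)}.$$
Then $Z_\psi\circ\Phi=\zeta Z_{\zeta\psi}$. With $x=\psi^6$ and $\vartheta=x\partial_x$, the $A_j$ are a basis of solutions of
$$\prod_{j=1}^5(\vartheta-j/6)-x\vartheta^5. \tag{3.1}$$
This is the Picard–Fuchs operator of the mirror sextic [GMP]. It is irreducible and underlies a polarized variation of Hodge structure of type $(1,1,1,1,1)$. Its exponents at $x=1$ are $0,1,2,3,\frac32$.

Identify $Z$ with a vector of $\Lambda_{\mathbb C}$ using $\chi$, and set
$$\mathsf m(\alpha)=\frac{|Z(\alpha)|}{\chi(Z,\bar Z)^{1/2}},\qquad DZ=Z'-\frac{\chi(Z',\bar Z)}{\chi(Z,\bar Z)}Z .$$
Thus $\partial_\psi\log\mathsf m(\alpha)^2=DZ(\alpha)/Z(\alpha)$.

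Let $V$ be the open set of charges for which $Z(p_0),\dots,Z(p_5)$ are the successive edges of a strictly convex anticlockwise hexagon.

**3.2.2. Lemma.**

(a) *Continuation around $\psi=1$ replaces $Z$ by $Z\circ T$. The function $Z_\psi(S_0)$ is $(1-\psi)^{3/2}$ times a unit near $1$.*

(b) *At every point of $B$, and at $\psi=1$, we have $\chi(Z,\bar Z)>0$. If $\alpha\in\Lambda_{\mathbb R}$ and $DZ(\alpha)=0$, then $\chi(\alpha,\alpha)$ is the squared Hodge norm of $\alpha$, and is at least $2\mathsf m(\alpha)^2$.*

(c) *We have $Z_\psi\in V$ for $0\le\psi<1$. At $\psi=1$, the numbers $q_k=Z_1(p_k)$ satisfy $q_{1-k}=\bar q_k$ and*
$$0<q_0=q_1<\operatorname{Re}q_2,\qquad 0<\arg q_2<\pi/2<\arg q_3<\pi .$$

*Proof.* (a) Stirling's formula gives $h_m\sim216(2\pi)^{5/2}m^{-5/2}$. So the singular part of $A_j$ is $\sin^5(\pi j/6)$ times a fixed function. By the eigenvalues in §3.1.1, the singular part of $Z$ is a multiple of $\chi(\mathcal O,-)$. The monodromy is therefore $M=1-\chi(\mathcal O,-)v$ for some vector $v$.

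The monodromy $M\Phi$ at infinity is unipotent. Its characteristic polynomial determines $v$, since the classes $\Phi^k\mathcal O$ span. As $T\Phi=L$ on $\Lambda$, we get $M=T$. Hence $Z(S_0)$ changes sign, and is the solution of exponent $\frac32$.

(b) By irreducibility, the invariant bilinear and Hermitian forms are unique up to scalars. So the forms defined by $\chi$ polarize the variation, the sign being checked at $\psi=0$. Now $Z$ spans $H^{4,0}$ and $DZ$ spans $H^{3,1}$. The form is negative on $H^{3,1}\oplus H^{1,3}$ and positive on its orthogonal complement.

At $\psi=1$ the monodromy is finite, so the variation extends on a double cover. The limits of $Z$ and $Z'$ are independent, because $0$ and $1$ are exponents. The same argument therefore applies there.

(c) The solution of exponent $\frac32$ is the Mellin convolution of the positive functions $x^{j/6}(1-x)^{-j/6}$ on $(0,1)$. Hence $Z_\psi(S_0)=2i\operatorname{Im}Z_\psi(p_1)$ does not vanish for $\psi<1$.

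Up to rounding, $(h_1,\dots,h_5)=(178467,\,13307,\,3348.7,\,1331.7,\,670.2)$. The bound $h_m\le216(2\pi)^{5/2}m^{-5/2}e^{3/m}$ shows that the remaining terms in each residue class add up to less than $350$. For $0<\psi\le1$, the positive ratios $a_j=A_j/A_1$ therefore satisfy
$$1.155\psi\le a_2\le1.2\psi,\quad a_3\le0.67\psi^2,\quad 0.1155\psi^3\le a_4\le0.15\psi^3,\quad a_5\le0.006 .$$
Up to a common positive factor, the values $q_k=Z_\psi(p_k)$ are given by $q_{1-k}=\bar q_k$ and
$$\begin{aligned}q_1&=\tfrac{\sqrt3}2(1-a_5)-\tfrac12(a_2-a_4)+i\big[\tfrac12(1+a_5)-\tfrac{\sqrt3}2(a_2+a_4)+a_3\big],\\ q_2&=a_2-a_4+i(1-a_3+a_5),\\ q_3&=-\tfrac{\sqrt3}2(1-a_5)-\tfrac12(a_2-a_4)+i\big[\tfrac12(1+a_5)+\tfrac{\sqrt3}2(a_2+a_4)+a_3\big].\end{aligned}$$
So $q_3$ lies in the second quadrant. Also $0.31\le\operatorname{Re}q_1<1$, $\operatorname{Im}q_2\ge0.33$ and $\psi\le\operatorname{Re}q_2\le1.2\psi$. Finally,
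$$0\le\psi\operatorname{Im}q_1\le\psi(0.503-\psi+0.67\psi^2-0.1\psi^3)<0.083 .$$
Since $1.2\cdot0.083<0.31\cdot0.33$, we have $\arg q_1<\arg q_2$. All claims follow. ∎

## 4 The Stringy Kähler Family

### 4.1 Gluing

**4.1.1.** Let $\mathcal A=D^b(A_5)$. Consider a semiorthogonal decomposition $\langle\mathcal C_1,\dots,\mathcal C_\mu\rangle$ of a smooth proper category, with each $\mathcal C_j$ equal to $D^b(\mathbb C)$ or $\mathcal A$. There are no morphisms from $\mathcal C_j$ to $\mathcal C_i$ for $i<j$.

Give $\mathcal C_j$ a stability condition from a fixed compact family, rescaled by $e^{\ell_j}$ with $\ell_j\in\mathbb C$. Let $Z$ be the sum of the charges, and $\mathcal U_\phi$ the extension closure of the $\mathcal P_j(>\phi)$. Fix $0<\eta\le1/(100\mu)$. Call $\phi$ *admissible* if its distance from all phases of stable objects in the $\mathcal C_j$ is at least $\eta$. There are at most $15\mu$ such phases modulo $1$, so admissible $\phi$ exist.

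**Lemma.** *There is $N$ with the following property. Suppose that for all $i<j$,*
$$\operatorname{Re}(\ell_j-\ell_i)\ge N\quad\text{or}\quad\operatorname{Im}(\ell_j-\ell_i)\ge N. \tag{4.1}$$
*Then $Z$ lifts to a stability condition with $\mathcal P(>\phi)=\mathcal U_\phi$ for admissible $\phi$, depending continuously on the data. If the decomposition is indexed by a poset, only comparable pairs need satisfy (4.1).*

*Proof.* By [BBD, §1.4], $\mathcal U_\phi$ is the aisle of a bounded t-structure with finite length heart. Its simple objects are the intermediate extensions $\tilde E$ of the simple objects $E\in\mathcal P_j(\phi,\phi+1]$. The cone $Q$ of $E\to\tilde E$ has components only in the $\mathcal C_i$ with $i<j$, and these lie in $\mathcal P_i(>\phi+1)$.

The object $\tilde E$ is obtained by at most $\mu$ truncations. A fixed object has finitely many truncations in our family of t-structures and their shifts. So the pairs $(E,Q)$ form a finite set up to shift, independent of the $\ell_j$.

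For large $N$, the $i$-th component of $Q$ therefore vanishes if $\operatorname{Im}(\ell_j-\ell_i)\ge N$, as its phases would be too small. The other components have charge $O(e^{-N})|Z(E)|$. Thus $Z$ is a stability function on the heart for admissible $\phi$. The result is independent of $\phi$ by Lemma 2.1.2, and continuous because these hearts are locally constant.

For a poset, $\mathcal U_\phi$ does not depend on the total order refining it. So when treating $\mathcal C_j$, we may list the indices $i\le j$ first. ∎

### 4.2 Construction

**4.2.1. Proposition.** *The periods $Z_\psi$ lift to a holomorphic family $\sigma_\psi$ of stability conditions on $X$ over $B$. The member $\sigma_G$ at the base point $\psi=0$ satisfies $\Phi^*\sigma_G=\sigma_G+\frac13$.*

The proof occupies the rest of §4.2.

**4.2.2.** The category $\mathcal A$ consists of graded matrix factorizations of $x^6$. It is also the Fukaya category of $\mathbb C$ with six ends. By [HKK], each flat structure $e^{-u^6+cu}du$ gives a stability condition $\tau_c$ on it. Its stable objects are the saddle connections and its charge is the period. The rotation $u\mapsto\zeta u$ acts as the grading shift, which pulls $\tau_c$ back to $\tau_{\zeta c}+\frac13$.

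Let $\mathcal D=\mathcal A^{\otimes6}$, with grading shifts $\Phi_1,\dots,\Phi_6$. For $c\in\mathbb C^6$ put
$$f=f_{\psi,c}=\sum_{k=1}^6(u_k^6-c_ku_k)+6\psi u_1\cdots u_6 .$$
For $\psi^6\ne1$, the groups $H_6(\mathbb C^6,\{\operatorname{Re}f\gg0\})$ form a local system [Ph]. At $\psi=0$ the fibre is $K(\mathcal D)$, and by Thom–Sebastiani its Seifert form is the Euler form. Integrating $e^{-f}du$ defines charges $Z_{\psi,c}$ on $\mathcal D$.

**4.2.3.** Suppose $f$ has non-degenerate critical points with distinct values $w_j$. For generic $\theta\in[\frac\pi8,\frac{3\pi}8]$, take the thimbles over the rays $w_j+e^{-i\theta}\mathbb R_{\ge0}$, ordered by decreasing $\operatorname{Im}(e^{i\theta}w_j)$. They form a semiorthonormal basis. Assume it is the class of a full exceptional collection $(E_j)$.

Replacing $c$ by $Rc$ multiplies the $w_j$ by $R^{6/5}$. As $R\to\infty$, Laplace's method gives $Z(E_j)=e^{\ell_j}$, where $\ell_j+w_j$ converges after subtracting a real term common to all $j$. For $i<j$ we have $\operatorname{Im}(e^{i\theta}(\ell_j-\ell_i))\to\infty$. So (4.1) holds for large $R$, and we obtain a glued stability condition.

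As $(\psi,c,\theta)$ varies, the basis changes when the ray from some $w_j$ passes over some $w_i$. We then mutate $E_j$ through $E_i$. The new collection has the class of the new basis, since both are determined by semiorthogonality. At such a crossing $\operatorname{Im}(\ell_i-\ell_j)\to+\infty$. So the copies of $E_i$ used have much larger phase than $E_j$, and $\mathcal U_\phi$ does not change.

Mutations satisfy the braid relations. Hence, over a compact simply connected family of such $(\psi,c)$, one initial collection gives a continuous lift of $Z_{\psi,Rc}$ for all large $R$.

**4.2.4.** The same construction works in one variable, where the thimbles are arcs. There it recovers $\tau_c$ for $|c|\ge R_0$. To see this, it is enough to treat one direction of $c$ in which the $\operatorname{Im}w_j$ are distinct. We may then take $\theta=0$.

Along the $j$-th thimble, the phase of $e^{-u^6+cu}du$ is $-\operatorname{Im}w_j/\pi+O(1)$. A saddle connection whose phase is above this range maps to $E_j$ only in positive degrees, and dually for phases below it. So the HN phases of $E_j$ lie in the same range.

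The indecomposable summands of the first HN factor $A$ of $E_j$ map non-trivially to $E_j$, so they belong to a fixed finite set. As the ranges for different $j$ move apart, $\operatorname{Hom}^*(E_i,A)=0$ for $i>j$ and $\operatorname{Hom}^*(A,E_i)=0$ for $i<j$. Thus $A\in\langle E_j\rangle$, and $E_j$ is semistable. Choosing the branches of the $\ell_j$ accordingly, the glued heart lies in the heart of $\tau_c$, so the two agree.

**4.2.5.** Now let $\psi=0$. If all $|c_k|\ge R_0$, use the external products of thimbles with the product order. For comparable pairs, $\operatorname{Im}(e^{i\theta}(\ell_j-\ell_i))$ is a sum of large positive terms. So Lemma 4.1.1 applies, after enlarging $R_0$. If one $|c_k|$ is at most $2R_0$ and the others are much larger, apply it with the $k$-th factor $(\mathcal A,\tau_{c_k})$ as a block.

By §4.2.4, in both cases and for suitable $\phi$, the aisle $\mathcal U_\phi$ is generated by the external products of $\tau_{c_k}$-stable objects whose phases add up to more than $\phi$. So these lifts agree on overlaps and are equivariant under every $\Phi_k$. Call their common domain $\Omega$.

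For $v\in(\mathbb C^*)^6$ and large $R$, consider the discs
$$c_k=Rv_k\big(\lambda-(1-s)k/12\big),\qquad|\lambda|\le1,\quad s\in[0,1].$$
The disc $s=0$ and all the boundaries lie in $\Omega$. By Lemma 2.2.1, the disc $c=R\lambda v$ lifts. Its centre is independent of $v$ by connectedness. Hence each $\Phi_k$ raises its phases by $\frac13$.

**4.2.6.** Let $\psi(s)$ be a path from $0$ avoiding $\psi^6=1$. For each $\psi$, a general $v$ gives non-degenerate critical points with distinct values, because $\partial w_j/\partial c$ is minus the $j$-th critical point. Choose such $v(s)$ continuously.

By §4.2.3, the boundaries of the discs $(\psi(s),R\lambda v(s))$ lift, starting from the product collection. The lifted boundary closes up for $s=0$, hence for all $s$. Lemma 2.2.1 lifts the discs. Their centres lift the path $Z_{\psi(s),0}$.

The finite group generated by the $\Phi_i\Phi_j^{-1}$ fixes these charges and the initial stability condition. So it fixes the whole lift. Its equivariant category is $D^b(X)$, and invariant stability conditions descend to it [Po], [ALT, §2].

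By adjunction, the descended charge is a combination of the forms $\chi(S_k,-)$. The residue field corresponds to a product of arcs joining adjacent ends. Expanding its period in $\psi$, using $\int_0^\infty u^{m-1}e^{-u^6}du=\Gamma(m/6)/6$, gives a constant multiple of $Z_\psi(S_k)$. This proves Proposition 4.2.1. ∎

### 4.3 Convex Hexagons

**4.3.1. Proposition.** *Every path in $V$ starting at the charge of $\sigma_G$ lifts, and $\Phi^*\sigma\le\sigma+1-\epsilon$ along the lift for some $\epsilon>0$.*

*Proof.* For $Z\in V$, the charge $Z\circ(\Phi-1)^{-1}$ sends the $p_k$ to the vertices of the hexagon, measured from their mean. So it lies in $V$ again.

As $n\to\infty$ through multiples of $3$, the charge $Z\circ(\Phi-1)^{-n}$ tends to the $\zeta^{\pm1}$-part of $Z$. This part has real rank two. Indeed, each sequence $\operatorname{Im}(e^{i\theta}Z(p_k))$ has sum zero and two cyclic sign changes, so its first harmonic is non-zero. Thus our path, composed with $(\Phi-1)^{-n}$, tends to a path in the $\mathrm{GL}_2^+(\mathbb R)$-orbit of $\sigma_G$. The proposition holds near that orbit.

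Fix a large $n$. Choose $\lambda_j=e^{-i\pi\theta_j}$ with $\theta_1$ very small and $\theta_{j+1}=\theta_j/2$. Put $Z^{[j]}=Z\circ\prod_{j<i\le n}(\Phi-\lambda_i)^{-1}$. The claim holds for $Z^{[0]}$.

Suppose it holds for $Z^{[j]}$ with $j<n$. By Lemma 3.1.2(b), the $S_k$ are stable along the lift. Their phases increase with $k$, since this holds at the start and $Z^{[j]}\circ(\Phi-1)\in V$. The same lemma then gives $\sigma\le\Phi^*\sigma$. Lemma 2.3.1(b) yields the claim for $Z^{[j+1]}$. ∎

## 5 Boundary of the Family

### 5.1 The Conifold Point

**5.1.1.** Write $S=S_0$ and $m_G=m_{\sigma_G}$, and normalize $\phi_{\sigma_G}(S)=\frac12$. Call a stable object *ordinary* if it is not a shift of $S$.

**Proposition.** *Let $|1-\psi|$ be small and $|\arg(1-\psi)|\le2\pi$.*

(a) *The object $S$ is $\sigma_\psi$-stable, and ordinary objects satisfy $m_G(E)\le C|Z_\psi(E)|$.*

(b) *An anticlockwise loop around $1$ replaces $\sigma_\psi$ by $(T^{-1})^*\sigma_\psi$.*

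**5.1.2.** *Proof.* Near $Z_1$ the set $V$ is a half-ball. It lifts by Lemma 3.2.2(c) and Proposition 4.3.1. Fix a small real form $w$ with $w(p_0)=0<w(S)$. Let $\tau^\epsilon$ be the lift of $Z_1+i\epsilon w$, for $0<\epsilon\le1$.

As $\epsilon\to0$, Lemma 3.2.2(c) gives the limiting phases
$$\phi(S_0)=\tfrac12,\quad\phi(S_1)=b\in(0,\tfrac12),\quad\phi(S_2)\in(\tfrac12,\tfrac32),\quad\phi(S_3)=\tfrac32,\quad\phi(S_{-k})=1-\phi(S_k).$$
So the phases decrease only from $S_{-1}$ to $S_0$ and from $S_0$ to $S_1$.

We claim that ordinary $\tau^\epsilon$-stable objects satisfy $\|E\|\le C|Z(E)|$, uniformly in $\epsilon$. Otherwise there are such objects $E_n$, with $\epsilon_n\to0$ and phases $\phi_n\to\phi\in[0,1)$, whose normalized classes tend to some $\alpha\ne0$ with $Z_1(\alpha)=0$.

Let $w'$ be a small real form vanishing on $p_0$ and $p_1$. Adding $\pm e^{i\pi\phi_n}w'$ to the charge stays in $V$ and preserves $\mathcal P(\phi_n)$. So $|w'(E_n)|<|Z(E_n)|$, and $w'(\alpha)=0$. It follows that $\alpha=a[S]$ with $a\ne0$.

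Suppose $\phi=0$. By Lemma 3.1.2(b), $\Phi E_n\in\mathcal P[\phi_n,\phi_n+1]$ and $\Phi^{-1}E_n\in\mathcal P[\phi_n-1,\phi_n]$. Hence $a\operatorname{Im}Z_1(S_1)\ge0\ge a\operatorname{Im}Z_1(S_{-1})$. Both imaginary parts are positive, which is a contradiction.

Suppose $\phi>0$, and add $e^{i\pi\phi_n}w$ to the charge. The resulting stability conditions converge inside the lift of $V$. The object $E_n$ stays stable of phase $\phi_n$, so $a>0$. The phase of $S$ now lies between $\phi_n$ and $\frac12$, and tends to $\phi$.

If $\phi_n\le\frac12$, apply Lemma 3.1.2(b) to the first HN factor of $\Phi^{-1}E_n$, in case its phase exceeds $\phi_n$. The object $S'$ is $S_{-1}$ or $S_0$. The former is excluded since $\operatorname{Hom}(S,E_n)=0$. So
$$\Phi^{-1}E_n\in\mathcal P[\phi_n-1,\phi_n+o(1)],$$
with mass $O(\|E_n\|)$. In the limit $a\sin\pi(1-b-\phi)\le0$, a contradiction. If $\phi_n\ge\frac12$, the same argument for $\Phi E_n$ gives $a\sin\pi(b-\phi)\ge0$, again a contradiction. This proves the claim.

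Along the ray $\tau^\epsilon$, the form $\operatorname{Re}Z$ is constant. So by (D3), an ordinary object never acquires a shift of $S$ as a factor. By the claim, its mass changes by a bounded factor along the ray. Hence (a) holds for all $\tau^\epsilon$.

**5.1.3.** Suppose $S$ is $\tau$-stable, and let $D(\tau)$ be the best constant in (a) for $\tau$. For any object $E$, let $a_i$ be the number of its factors equal to $S[i]$. Let $h$ be the sum of $\dim\operatorname{Hom}^*(S,-)$ over its ordinary factors. By Lemma 3.1.2(c), $h\le CD(\tau)m_\tau(E)$.

The algebra $\operatorname{Ext}^*(S,S)$ lives in degrees $0$ and $4$. So the spectral sequences of the filtration by factors give
$$a_i\le\dim\operatorname{Hom}(S[i],E)+h+a_{i+3},\qquad a_i\le\dim\operatorname{Hom}(E,S[i])+h+a_{i-3}. \tag{5.1}$$

Consider a path $\tau_s$ starting at $\tau^\epsilon$ with $\epsilon\le\eta$. Assume that its charge travels a distance at most $\eta$, and that $\arg Z(S)$ has total variation at most $4\pi$. Suppose that, up to time $s$, the object $S$ is stable and $\int D(\tau)\|dZ\|\le1$. Then all phases move by a bounded amount.

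Let $E$ be ordinary at time $s$. At earlier times, the first inequality of (5.1) gives $\sum a_i\le C(m_G(E)+D(\tau)m_\tau(E))$. Thus
$$|dm_\tau(E)|\le C\big(m_G(E)+D(\tau)m_\tau(E)\big)\|dZ\|. \tag{5.2}$$
By Gronwall's inequality, $m_{\tau_0}(E)\le C|Z_s(E)|+C\eta\,m_G(E)$.

Since $E$ is ordinary at time $s$, there is $i_0$ such that $\operatorname{Hom}(S[i],E)=0$ for $i\ge i_0$ and $\operatorname{Hom}(E,S[i])=0$ for $i<i_0$. At time $0$, the two inequalities (5.1) then give $\sum a_i\le Ch$. Hence $m_G(E)\le Cm_{\tau_0}(E)$.

For small $\eta$ we conclude that $D(\tau_s)\le C_1$, with $C_1$ independent of $\eta$. Shrink $\eta$ so that $C_1\eta<1$ and $S$ is lighter than every ordinary object. Then the two suppositions persist along the whole path.

Each $\sigma_\psi$ in the statement is reached by such a path. First go straight from a suitable $\tau^\epsilon$ to $\sigma_{1-\rho}$, where $\rho=|1-\psi|$, keeping $Z(S)$ fixed. Then follow the circle of radius $\rho$. This proves (a).

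**5.1.4.** Let $\sigma=\sigma_{1-\rho}$, and let $\tau$ be its continuation around the circle. The phase of $S$ rises by $3$, and $TS=S[-3]$. So $\sigma$ and $T^*\tau$ have the same charge and give $S$ the same phase.

Let $E$ be ordinary for $\sigma$, of phase $\phi$. Weight the mass of each factor of phase $\phi'$ by $\cosh(\phi'-\phi)$. As in (5.2), the weighted mass of $E$ changes by $O(\rho)|Z(E)|$ around the circle. The object $TE$ differs from $E$ by $O(|Z(E)|)$ shifts of $S$, at bounded distance from $\phi$. By (D4), its weighted $\tau$-mass is at most $(1+C\rho)|Z(E)|$. Its unweighted mass is at least $|Z(E)|$.

So for small $\rho$, the $T^*\tau$-factors of $E$ at distance $\ge1$ from $\phi$ have mass at most $\frac12|Z(E)|$. The same holds with $\sigma$ and $T^*\tau$ exchanged.

If $d(\sigma,T^*\tau)>1$, some object stable for one of the two has an extreme factor at distance $\ge1$ for the other. The non-zero morphism between them shows that this factor has the same property. Iterating produces stable objects of arbitrarily small mass, which is impossible. Now Lemma 2.1.2 gives $\sigma=T^*\tau$, proving (b). ∎

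### 5.2 The Large Volume Point

**5.2.1.** For $|\psi|>1$ write $\psi^{-6}=e^{2\pi it}$ and $y=\operatorname{Im}t$. Continue the family from the sector $0<\arg\psi<\pi/3$ to the upper half-plane, and multiply its charge by $\psi$. Denote the result by $\sigma_t$. Propositions 4.2.1 and 5.1.1(b) give $\sigma_{t-1}=(T^{-1}\Phi)^*\sigma_t=L^*\sigma_t$.

All exponents of (3.1) at infinity vanish. So for large $y$, after dividing by a unit,
$$Z_t(\alpha)=-\int_Xe^{-tH}\gamma(e^{2\pi it})\operatorname{ch}\alpha,$$
where $\gamma\in1+H\,\mathbb C[H]$ is holomorphic near $0$. Put $\|\alpha\|_t=\sum_jy^j|\int H^je^{-(\operatorname{Re}t)H}\operatorname{ch}\alpha|$. Lemma 2.2.2, on the disc of radius $y/2$ about $t$, gives
$$\|E\|_t\le C|Z_t(E)|\quad\text{for }\sigma_t\text{-semistable }E,\qquad\text{while}\quad\chi(Z_t,\bar Z_t)\asymp y^4. \tag{5.3}$$
Consequently $d(\sigma_t,L^*\sigma_t)=O(1/y)$. Replacing $\gamma$ by $(1-e^{-6H})/6H$ deforms $\sigma_t$ to a stability condition $\sigma'_t$ at distance $O(1/y)$.

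**5.2.2. Lemma.** *If $L^*\sigma\le\sigma+1$, then all $\mathcal O_x$ are semistable of one phase. Two such stability conditions with the same charge differ by an even shift.*

*Proof.* By [Po, Corollary 2.2.2], the hypothesis lets us restrict $\sigma$ to a smooth hyperplane section, declaring an object semistable when its pushforward is. The restriction again satisfies $\sigma\le L^*\sigma\le\sigma+1$, so we can iterate.

On a curve of positive genus, the stability conditions form one free $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$-orbit [Ma]. Any two points of $X$ are joined by a chain of smooth curve sections, so the first claim follows. Normalize $\sigma,\tau$ to give points the same phase. They then agree on all curve sections.

Let $Y$ be a section of dimension at least two. Assume they agree on all smooth hyperplane sections $Y'\subset Y$. Take $A\in\mathcal P_\sigma(>\phi)$ and $A'\in\mathcal P_\tau(\le\phi-1)$. For $k\ge0$, the restriction $A(k)|_{Y'}$ lies in $\mathcal P_\sigma(>\phi)$, and hence in $\mathcal P_\tau(>\phi)$. So the equation of $Y'$ induces isomorphisms
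$$\operatorname{Hom}(A(k),A')\to\operatorname{Hom}(A(k-1),A').$$

The ratios of linear forms therefore act on $\operatorname{Hom}(A,A')$ by commuting operators. A common eigenvector would give a point of projective space, and a general hyperplane through it would contradict these isomorphisms. So $\operatorname{Hom}(A,A')=0$. By symmetry and Lemma 2.1.2, $\sigma=\tau$ on $Y$. ∎

**5.2.3.** Li's stability conditions on $\mathbb P^5$ have charge $-\int e^{-tH}\operatorname{ch}$, for $t$ with rational coordinates [Li2]. We use the following properties [CF, §2].

- Sheaves lie in $\mathcal P(-4,1]$.
- The functor $L$ raises phases by an amount in $[0,5/(\pi y)]$.
- For large $y$ they restrict to $X$.

Also $\mathcal O_{\mathbb P^5}(k)$ is semistable, because its pullback to the product of elliptic curves used in the construction is stable [FLZ]. The first two properties force its phase to be $1+\frac5\pi\arg(k-t)$, with argument in $(-\pi,0)$.

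By Lemma 5.2.2, the restriction to $X$ equals $\sigma'_t$ after an even shift, which we now make. In particular, our family lies in $\operatorname{Stab}^\dagger(X)$.

### 5.3 Gieseker Stability

**5.3.1. Proposition.** *Let $\alpha$ be the class of a sheaf of dimension at most one. For large $|t|$ with $\frac\pi{10}\le\arg t\le\frac{9\pi}{10}$, the $\sigma_t$-semistable objects of class $\alpha$ and phase in $(0,1]$ are the Gieseker semistable sheaves.*

*Proof.* By (5.3), the factors of an object of mass $O(|t|)$ project to combinations of curve and point classes. Two such classes with the same phase are proportional. So their semistability does not change in the stated region, nor when $\sigma_t$ is deformed to $\sigma'_t$.

On the ray $\arg t=9\pi/10$, the phase of each $\mathcal O_{\mathbb P^5}(k)$ tends to $\frac12$. Resolving by line bundles, each fixed sheaf eventually lies in $\mathcal P'_t[\frac13,1]$. Hence an object that stays semistable, with phase in $(0,1]$, is a sheaf. It is Gieseker semistable because its subsheaves are subobjects.

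Conversely, a Gieseker semistable sheaf has mass at most $2|Z'_t(\alpha)|=O(|t|)$. Its HN factors therefore stay semistable along the ray. They are then sheaves of decreasing slope, so there is only one. The bounds are uniform over the bounded family of such sheaves. ∎

**5.3.2. Proposition.** *For $\alpha$ of positive rank, Gieseker stability in class $\alpha$ agrees with some point of $\operatorname{Stab}^\dagger(X)$.*

*Proof.* Fix $t$ with $y$ large, and let $W$ be the charge of $\sigma'_t$. Put $\Delta=L-1$ and $(\mu_1,\mu_2,\mu_3)=e^{i\pi/8}(\epsilon,\epsilon^2,\epsilon^4)$. Apply Lemmas 3.1.2(a) and 2.3.1(b) successively with $\lambda_j=1-\mu_j$. This gives $\nu_\epsilon$ with $\sigma'_t\le\nu_\epsilon\le\sigma'_t+3$ and charge
$$Z=W\circ\prod_j(\Delta+\mu_j)=\sum_{k=0}^3e_k(\mu)\,W\Delta^{3-k}. \tag{5.4}$$
Here $e_k$ is the elementary symmetric polynomial. Write the flat part of a Chern character as $\sum v_kH^k$. Then $-\frac16W\Delta^{4-k}$ is $v_k$ plus a combination of $v_0,\dots,v_{k-1}$. For $k=1$ it is $v_1-t_0v_0$, with $\operatorname{Im}t_0>0$.

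Let $W_j=Z\circ(\Delta+\mu_j)^{-1}$. Applying $\lambda_j$ last, by Lemma 2.3.1(a), gives the same stability condition modulo $\mathbb C$. Indeed, both lifts are continuous in the moduli $|\lambda_i|$ and agree when these are large. So semistable objects satisfy
$$\operatorname{Im}(Z\overline{W_j})\ge(\operatorname{Im}\mu_j)|W_j|^2,\qquad j=1,2,3. \tag{5.5}$$
Thus $|\mu_jW_j|\le C|Z|$. By partial fractions, each of the four terms of (5.4) is $O(|Z|)$. In particular $|v_0|+|v_1|\le C|Z|$.

**5.3.3.** We next locate sheaves. Points have phase $\frac{11}8$. Testing against them shows that sheaves have phases at most $\frac{11}8$, and that $\mathcal P(>\frac38)$ has no cohomology in positive degrees.

By §5.2.3 and the bounds on $\nu_\epsilon$, we have $\phi^-(\mathcal O(k))\ge\frac34$ for $k\gg0$ and $\phi^+(\mathcal O(k))\le\frac12$ for $k\ll0$. When $t$ moves horizontally, $\dot Z=6v_0+O(\epsilon)|Z|$ on semistable objects. So phases move with speed at most $C|\sin\pi\phi|+C\epsilon$. It follows that, for each fixed $k$ and small $\epsilon$, the phases of $\mathcal O(k)$ lie in a fixed compact subset of $(0,1)$.

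A long resolution by line bundles has its tail in $\mathcal P(>1)$. So each fixed sheaf has positive phases for small $\epsilon$.

Twist $\alpha$ by a large power of $L$. The Gieseker semistable sheaves of class $\alpha$ then have uniform resolutions by $\mathcal O(k)$ with $k\gg0$. They also embed uniformly in sums of line bundles. So their phases, and that of $\alpha$, lie in a fixed interval $I=[\frac34,1-\kappa]$ with $\kappa>0$.

**5.3.4.** Let $E$ be any object of class $\alpha$ with phases in $I$. Its mass is bounded, hence so is the sum of $|v_0|+|v_1|$ over its factors. Let $M$ be the sum of $|v_2|+\epsilon|v_3|+\epsilon^3|v_4|$ over its factors.

A factor of phase $\phi$ satisfies $\operatorname{Im}(e^{-i\pi\phi}W_j)\le0$ by (5.5), and $\sin\pi(\phi-\frac{j-1}8)$ is bounded below. For $j=1$, this bounds the sum of the positive parts of $v_2$ by $C+C\epsilon M$. The total of $v_2$ is fixed, so $\sum|v_2|\le C+C\epsilon M$. Taking $j=2$ and then $j=3$ gives the same bound for $\sum\epsilon|v_3|$ and $\sum\epsilon^3|v_4|$. Hence $M\le C$.

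For a non-zero class of rank zero obeying these bounds, the first non-zero term of (5.4) dominates. Its phase is near $0$, $\frac18$, $\frac28$ or $\frac38$ modulo $1$, and so is not in $I$. Therefore two factors of the same phase have proportional flat parts. So the HN filtration of $E$ does not change as $\epsilon$ decreases below a uniform bound.

An HN factor $E'$ is thus semistable for all small $\epsilon$, with phase in $I$. It has no cohomology in positive degrees. It has none in negative degrees either, as shifted sheaves have phases above $1$. So $E'$ is a sheaf.

For a subsheaf $F\subset E'$, the triangle $(E'/F)[-1]\to F\to E'$ gives $F\in\mathcal P(0,\phi(E')]$. By (5.4), $F$ has positive rank, and its reduced Hilbert polynomial is at most that of $E'$. Hence the HN filtration of $E$ is its Gieseker HN filtration. This proves the proposition and completes the proof of Theorem 1.2.3. ∎

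## 6 Semistable Invariants

### 6.1 Frames

**6.1.1.** Fix $\sigma\in\operatorname{Stab}^\dagger(X)$ and a phase $\phi$. Lemma 3.1.2(c) is a linear mass–Hom bound, which implies the support property on the full numerical lattice [ALT, §2]. By [NTT, Theorem 3.1], the stack $\mathfrak M_\alpha$ of semistable objects is then open in $\mathcal M$ and of finite type. It has a projective good moduli space $M_\alpha$.

**Definition.** A *frame* of $\mathfrak M_\alpha$ consists of a torsor $J\to M_\alpha$ under a vector bundle, and a vector bundle $\mathcal V$ on $\mathfrak M_\alpha\times_{M_\alpha}J$. At each polystable point $\bigoplus E_k\otimes\mathbb C^{m_k}$, the fibre of $\mathcal V$ must be the representation $\bigoplus(\mathbb C^{m_k})^{\oplus\rho(E_k)}$. Here $\rho$ is a fixed linear form, positive on the $E_k$.

A frame of a product $\prod\mathfrak M_{\alpha_i}$ consists of a torsor over $\prod M_{\alpha_i}$ and one such bundle for each factor. The stabilizers of the other factors must act trivially on it.

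The pullback of a frame along a direct sum map splits by weight into a frame of the product. It need not be an external sum of frames.

**6.1.2. Lemma.** *Frames exist.*

*Proof.* By the support property, there is an object $G$ with $\chi(G,-)>0$ on $\mathcal P(\phi)$. Let $P$ be the perfect complex $R\operatorname{Hom}(G,-)$. Take $J=\operatorname{Spec}A$ to be a Jouanolou device, so that global sections on $\mathfrak M_\alpha\times_{M_\alpha}J$ are exact. Call a bundle *standard* if its fibre at each closed point is a sum of the $\mathbb C^{m_k}$, all of which occur.

Suppose a standard bundle $W$ exists. Surjecting repeatedly onto the top cohomology represents $P$ by a finite complex of summands of powers of $W$. So $[P]=[Q]-[W^k]$ in the Grothendieck group of such summands. At closed points, each multiplicity in $Q$ exceeds that in $W^k$. The non-surjective maps $Q^N\to W^{kN}$ therefore have codimension greater than $N$ there. For $N\ge\dim A$, a general global map is surjective. Its kernel has class $N[P]$ and is a frame.

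Two such kernels, with the same $N$, satisfy $\mathcal V_1\oplus\mathcal V_i^k\cong\mathcal V_2\oplus\mathcal V_i^k$ for $i=1,2$ and large $k$. Hence $\mathcal V_1^{2k}\cong\mathcal V_2^{2k}$. So standard bundles over two affine open sets yield one over their union. The $g\in A$ for which a standard bundle exists over $A_g$ thus form an ideal, and existence is Zariski local.

Étale locally, the stack is a quotient by a stabilizer [AHR]. Its representation $\bigoplus(\mathbb C^{m_k})^{\oplus\chi(G,E_k)}$ gives a bundle with the class of $P$ nearby, which is standard. There is a finite locally free cover of $J$ which Zariski locally factors through this étale cover [St, Tag 02LH]. A standard bundle exists on that cover, and its pushforward is standard. ∎

### 6.2 Simple Wall-Crossing

**6.2.1.** We describe the construction for one flat class. For a product it is carried out in each factor.

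Let $\mathcal V$ have rank $N$, and consider objects $E$ with a full flag in $\mathcal V_E$. Maps from $[\mathbb A^1/\mathbb G_m]$ to $\mathfrak M_\alpha$ are filtrations in $\mathcal P(\phi)$ [AHLH]. So a subobject of class $\beta$ determines a subspace of $\mathcal V_E$ of dimension $\rho(\beta)$. It also determines the set $I\subset\{1,\dots,N\}$ of steps at which the induced flag jumps.

Choose $\xi_1>\dots>\xi_N$ and real linear forms $\lambda,\nu$, with $\nu$ positive on the classes that occur. Define the slope
$$\mu(I,\beta)=\Big(\sum_{i\in I}\xi_i+\lambda(\beta)\Big)\Big/\nu(\beta).$$
The frame bundle of $\mathcal V$ is affine over $J$. By the Hilbert–Mumford criterion, $\mu$-stability is GIT stability relative to $J$.

For generic parameters, disjoint sets have different slopes, so semistable points are stable. Their automorphisms are scalar: one of finite order would split both $E$ and its flag. The quotient $F_\alpha$ is thus a scheme, projective over $J$ and smooth over $\mathfrak M^{\rm pl}_\alpha$.

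By [BKLT, §2.2], such a scheme carries a CY4 pullback class $[F_\alpha]^{\rm vir}$. These classes satisfy torus localization and are compatible with smooth pullback [BKLT, §§2.2–2.4]. Let $u$ be the compactly supported Thom class of $J\to M_\alpha$, and $T_{\rm fl}$ the tangent bundle along the flags. Let $[F_\alpha]\in\mathfrak g$ be the pushforward of
$$c_{\rm top}(T_{\rm fl})\cap u\cap[F_\alpha]^{\rm vir}.$$
This class does not change under pullback to a further torsor. For products we obtain $[F_{\beta_1,\dots,\beta_n}]\in\mathfrak g^{\otimes n}$.

**6.2.2. Lemma.** *Cross a generic point of the wall $\mu(I,\beta)=\mu(I^c,\alpha-\beta)$ towards the side where $\mu(I,\beta)$ is smaller. Then $[F_\alpha]$ increases by the Lie bracket applied to $\sum[F_{\beta,\alpha-\beta}]$. The sum is over flat $\beta$ on the wall with $\rho(\beta)=|I|$.*

*Proof.* Choose $i\in I$ and $j\notin I$, and let $\mathcal L_i,\mathcal L_j$ be the corresponding graded lines of the flag. Form the quotient of $\mathbb P(\mathcal L_i\oplus\mathcal L_j)$ at the wall, with a small polarization along the fibres. This master space is projective over $J$ and smooth over $\mathfrak M_\alpha^{\rm pl}$.

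Scaling $\mathcal L_i$ gives a $\mathbb G_m$-action. Its fixed loci are the two spaces $F_\alpha$, with opposite normal weights, and the spaces $F_{\beta,\gamma}$ for all splittings $\alpha=\beta+\gamma$ on the wall. Apply localization, cap with $c_{\rm top}(T_{\rm fl})$ and $u$, and take the residue. The residues add up to zero by properness.

The remaining computation is that of [BKLT, §§6.2–6.3]. On $F_{\beta,\gamma}$, the moving part of $c_{\rm top}(T_{\rm fl})$ cancels the flag directions of the virtual normal bundle, together with the sign attached to them in [BKLT, §2.3]. What remains is the orientation sign and the inverse Euler class of the Ext complex. Its residue is the bracket. No product structure of the frame is used.

It remains to discard the non-flat $\beta$. By Macaulay duality, some $\eta\in H^1(T_X)$ has $\eta\lrcorner\operatorname{ch}_2\beta\ne0$. Pairing with the obstructions to deforming both objects along $\eta$ defines a cosection on $\mathfrak M_\beta\times\mathfrak M_\gamma$. It is surjective by semiregularity, and its square is a multiple of $\eta\lrcorner\eta\lrcorner\operatorname{ch}_2(\beta+\gamma)=0$ [BKP1, §4]. It pulls back to the obstruction theory defining $[F_{\beta,\gamma}]^{\rm vir}$. A surjective isotropic cosection forces this class to vanish [KiP]. ∎

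### 6.3 Proof of Theorem 1.2.4

**6.3.1.** Multiply the tensor factors in $U(\mathfrak g)$ and set
$$A_\alpha=\frac1{N!}\sum[F_{\beta_1,\dots,\beta_n}]\in U(\mathfrak g).$$
The sum runs over flat decompositions $\alpha=\sum\beta_k$ in phase $\phi$, and partitions $\{1,\dots,N\}=\bigsqcup I_k$. These must satisfy $|I_k|=\rho(\beta_k)$ and $\mu(I_1,\beta_1)>\dots>\mu(I_n,\beta_n)$. The $k$-th factor uses the parameters $(\xi_i)_{i\in I_k}$. Define $A_{\alpha_1,\dots,\alpha_m}\in U(\mathfrak g)^{\otimes m}$ in the same way.

These elements are independent of the parameters. At a generic wall, two adjacent blocks change their order. By Lemma 6.2.2, the resulting commutator cancels the jump of the term in which they form a single block.

They are also independent of the frame. Given two frames, pass to a common torsor, put flags in both, and divide by $N!\,N'!$. The same argument shows independence of the parameters $(\xi,\xi')$. For tiny $\xi'$, each space is a full flag bundle over the space for the first frame. Integrating along it and summing over partitions gives exactly $N'!$. So we recover the element for the first frame, and for tiny $\xi$ that for the second. In particular,
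$$A_{\alpha_1,\dots,\alpha_m}=A_{\alpha_1}\otimes\dots\otimes A_{\alpha_m}.$$

**6.3.2.** The coproduct of $U(\mathfrak g)$ splits a sequence of blocks into two subsequences. Conversely, two sequences merge uniquely by slope. With $A_0=1$, the coproduct of $A_\alpha$ is therefore
$$\sum_{\beta+\gamma=\alpha}A_{\beta,\gamma}=\sum_{\beta+\gamma=\alpha}A_\beta\otimes A_\gamma .$$
So $A=\sum A_\alpha$ is group-like, and we define $z_\alpha(\sigma)\in\mathfrak g$ by $\log A=\sum z_\alpha(\sigma)$. These classes have the stated degree and are $\Gamma$-equivariant. If there are no strictly semistable objects, $F_\alpha$ is a flag bundle over $J$, and $z_\alpha=[M_\alpha]^{\rm vir}$.

For $\sigma'$ near $\sigma$, take $\nu+i\lambda=e^{-i\pi\phi}Z_{\sigma'}$ and $\xi$ tiny. The flag spaces are then those of $\sigma'$. Grouping blocks by their $\sigma'$-phase gives (1.2).

Finally, for Gieseker stability use a framing functor, with $\xi_1=1$ and the other $\xi_i$ tiny. The first block then contains $1$, and its space is a flag bundle over the space of Joyce–Song pairs. Let $\partial$ be the derivation multiplying class $\beta$ by $\rho(\beta)$. The definition of $A$ becomes $\partial A=\Pi A$, where $\Pi$ is the series of pair invariants. Expanding $\partial A\cdot A^{-1}$ gives the relation defining the classes of [BKLT, Theorem 1.2.1]. ∎

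## 7 Attractor Flow

### 7.1 Strategy

**7.1.1.** By Proposition 5.3.2, Gieseker stability is a point of $\operatorname{Stab}^\dagger(X)$. Any such point is joined to our family by a compact path, along which finitely many applications of (1.2) suffice. So it is enough to prove Theorem 1.2.1 for the classes $z_\alpha(b):=z_\alpha(\sigma_b)$ with $b\in B$.

The normalized mass $\mathsf m$ is invariant under monodromy. Modulo $\Gamma$ and $\mathbb C$, every $\sigma_b$ lies in the cusp $y\ge y_0$, or over the set $B_0$ defined as follows. Take the sector $|\arg\psi|\le\pi/6$, slit it along $[1,\infty)$, and truncate it at $y\le y_0$. Adding the point $\psi=1$ makes $B_0$ compact.

Non-zero invariants satisfy three support inequalities.

(S1) On compact subsets of $B$, we have $\|\alpha\|\le C\mathsf m(\alpha)$.

(S2) Near $\psi=1$, either $\alpha=\pm[S]$ or $\|\alpha\|\le C\mathsf m(\alpha)$.

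(S3) In the cusp, we have $\|\alpha\|_t\le Cy^2\mathsf m(\alpha)$.

Here (S1) is the support property and (S3) is (5.3). For (S2), Proposition 5.1.1(a) gives $\alpha=\beta+n[S]$ with $\|\beta\|\le C\mathsf m(\alpha)$, and (1.1) gives $|n|\le C\|\beta\|+1$. The same proposition shows that, near $\psi=1$, the invariants $z_{\pm[S]}$ are shifts of $\pm e_{\mathcal O}$.

Instead of following flow lines, we will take a counterexample of least normalized mass.

**7.1.2. Lemma.** *For each $M$ there is $y(M)$ with the following property. If $y\ge y(M)$ and $\mathsf m(\alpha)\le M$, then $z_\alpha(t)$ is zero or a shift of some $z_{d,n}$.*

*Proof.* By (S3), a class of bounded mass with non-zero invariant has rank and $c_1$ equal to zero. Then $\operatorname{ch}_2=sH^2$ with $s\in\mathbb Z$, and $\chi(\alpha,\alpha)=6s^2$. So $s=0$ by (1.1).

The mass of such a class stays bounded along the vertical ray above $t$. So all classes contributing to its wall-crossing are again of this form. Those with equal phase are proportional, and (1.2) shows that $z_\alpha$ is constant on the ray. Now apply Proposition 5.3.1. ∎

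### 7.2 Proof of Theorem 1.2.1

**7.2.1.** Take $y_0\ge y(1)$. Let $\mathcal R$ be the set of $\alpha\in\Lambda$ with $\chi(\alpha,\alpha)=2$ and $DZ(\alpha)=0$ at some point of $B_0\cup\{1\}$. By Lemma 3.2.2(b), these classes have bounded Hodge norm on a compact set. So $\mathcal R$ is finite.

For $\alpha\in\mathcal R$, finitely many classes enter the wall-crossing of $\alpha$ over $B_0$, by (S1) and (S2). Their walls are semianalytic, in the coordinate $\sqrt{1-\psi}$ near $1$. So $z_\alpha(b)$ takes finitely many values on $B_0$, up to shift. Let $r_1,\dots,r_k$ be all these values.

Let $\mathfrak s\subset\mathfrak g$ be the Lie subalgebra generated by the $\Gamma$-translates of $e_{\mathcal O}$, the $z_{d,n}$ and the $r_i$. Call $(\alpha,b)$ *bad* if $z_\alpha(b)\notin\mathfrak s$. Suppose that bad pairs exist, and let $M_0$ be the infimum of their normalized masses.

By Lemma 7.1.2, a minimizing sequence stays out of the far end of the cusp. Applying $\Gamma$ and passing to a subsequence, its points converge in $B$, or converge to $\psi=1$ within $B_0$. By (S1) and (S2), we may assume that its class $\alpha$ is constant.

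**7.2.2.** Suppose the limit is $b\in B$, so that $\mathsf m_b(\alpha)=M_0>0$. By (1.2) and the Baker–Campbell–Hausdorff formula, for $b'$ near $b$ the difference $z_\alpha(b')-z_\alpha(b)$ is a sum of brackets of two or more classes $z_{\beta_i}(b)$. The $\beta_i$ have a common phase and add up to $\alpha$. Each has mass less than $M_0$, so the difference lies in $\mathfrak s$.

Hence $(\alpha,b')$ is bad for all $b'$ near $b$, including $b$ itself. So $b$ is a local minimum of $\mathsf m(\alpha)$, and $DZ(\alpha)=0$. Lemma 3.2.2(b) and (1.1) give
$$0<2M_0^2\le\chi(\alpha,\alpha)\le2 .$$
Since $\Lambda$ is even, $\chi(\alpha,\alpha)=2$, and $M_0\le1$. By Lemma 7.1.2 we may take $b\in B_0$. Then $\alpha\in\mathcal R$, which contradicts badness.

**7.2.3.** Suppose the limit is $\psi=1$. Then $\alpha\ne\pm[S]$. By (S2), the non-zero invariants near $1$, other than $z_{\pm[S]}$, have mass at least some $\kappa>0$. By (1.1), finitely many classes $\alpha+n[S]$ have non-zero invariants. Their masses all tend to $M_0$ at $\psi=1$. Shrink the slit neighbourhood of $1$ so that these masses are below $M_0+\kappa/2$.

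Consider a bracket in the wall-crossing formula for $\alpha+n[S]$. If at least two of its entries have class different from $\pm[S]$, then each of these has mass below $M_0$, and the bracket lies in $\mathfrak s$. Otherwise its one such entry has class in $\alpha+\mathbb Z[S]$.

So the condition that $z_{\alpha+n[S]}\in\mathfrak s$ for all $n$ is locally constant. It fails along our sequence, and hence fails on the whole slit neighbourhood. For every $\psi$ there, some $n$ therefore satisfies $\mathsf m_\psi(\alpha+n[S])\ge M_0$.

By Lemma 3.2.2(a), for each of the finitely many $n$,
$$\log\mathsf m_\psi(\alpha+n[S])=\log M_0+\operatorname{Re}\Big((\psi-1)\frac{DZ_1(\alpha)}{Z_1(\alpha)}\Big)+O(|\psi-1|^{3/2}).$$
As $\psi-1$ may have any argument, $DZ_1(\alpha)=0$. As before, $\chi(\alpha,\alpha)=2$ and $\alpha\in\mathcal R$. This contradicts the badness of the pairs in our sequence.

**7.2.4.** So there are no bad pairs. Apart from identifying the generators of $\mathfrak s$, the argument used only (1.1), (1.2), equivariance and (S1)–(S3). It therefore holds in the Lie algebra generated by symbols $z_\alpha(b)$ subject to these relations alone. This is the universality asserted in Theorem 1.2.1. ∎
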